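# The cubic Schrödinger equation is well posed in the energy space on every compact three-manifold, with or without boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic nonlinear Schrödinger equation is locally well posed in $H^1$, with unconditional uniqueness and an analytic flow map, on every compact Riemannian three-manifold. A smooth boundary is allowed, with Dirichlet or Neumann conditions. In particular, the defocusing equation is globally well posed in the energy space on every smooth bounded domain of $\mathbb R^3$. The main step is an endpoint bilinear estimate for Lipschitz metrics, proved by following Schrödinger tubes beyond the semiclassical time.

## 1. Introduction

Throughout, $(M,g)$ has dimension three and is one of the following:

1. a smooth compact manifold with smooth, possibly empty, boundary;
2. a closed manifold with a Lipschitz metric;
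3. a domain in $\mathbb R^3$ with smooth compact boundary, with no non-trapping assumption.

Let $\Delta$ be the Laplacian, with Dirichlet or Neumann conditions if there is a boundary. Let $\mathcal H^s$ be the Sobolev scale of $1-\Delta$. Thus $\mathcal H^1=H^1_0(M)$ in the Dirichlet case and $\mathcal H^1=H^1(M)$ otherwise. We study

$$i\partial_tu+\Delta u=\sigma|u|^2u,\qquad \sigma=\pm1. \tag{NLS}$$

### Previous results

*Closed smooth manifolds.* Burq, Gérard and Tzvetkov [6] proved that the defocusing equation is globally well posed in $H^s$ for $s>1$, and that weak $H^1$ solutions are unique. Lipschitz well-posedness in $H^1$ was known for special geometries, such as $\mathbb T^3$ [5], and $S^3$ and $S^2\times S^1$ [7]. It is conjectured in [7, §1] that it holds on every closed three-manifold for all subquintic nonlinearities. For smoother data, Sobolev norms grow at most exponentially [15], and at most like $e^{C\sqrt t}$ in nonpositive curvature [11].

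*Domains.* For a general smooth bounded domain with Dirichlet conditions, the best result I know is due to Planchon [13], using the Strichartz estimates of [3]. It gives global well-posedness in $\mathcal H^s$ for $1<s\le3$, with triple exponential bounds. It also gives local well-posedness in a space slightly smaller than $B^1_{2,1}$. The energy space is not reached. More is known in special cases, including a model strictly convex domain [12] and non-trapping exterior domains [1].

### New results

A *solution* on an interval $I$ is a function $u\in L^\infty_{\rm loc}(I;\mathcal H^1)$ satisfying (NLS) in the sense of $\mathcal H^{-1}$-valued distributions. Such a function is continuous with values in $L^2$.

**Theorem 1.** There are $c,C>0$, depending only on $(M,g)$, such that the following hold for all $R\ge1$.

**(a)** If $\|u_0\|_{\mathcal H^1}<R$ and $T=cR^{-4}$, there is a solution $u\in C([-T,T];\mathcal H^1)$ with $u(0)=u_0$. The map $u_0\mapsto u$ is real analytic.

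**(b)** If $u,\tilde u$ are solutions on $I\ni0$, both bounded by $R$ in $\mathcal H^1$, then
$$\|u(t)-\tilde u(t)\|_{\mathcal H^k}\le 2e^{CR^4|t|}\|u(0)-\tilde u(0)\|_{\mathcal H^k},\qquad k=0,1.$$
In particular, solutions are unique.

**(c)** If $u$ is as in (b) and $u(0)\in\mathcal H^2$, then $\|u(t)\|_{\mathcal H^2}\le Ce^{CR^4|t|}(\|u(0)\|_{\mathcal H^2}+R^3)$.

**(d)** Mass and energy are conserved. If $\sigma=1$, all solutions extend globally. For every $T$, the flow map $\mathcal H^1\to C([-T,T];\mathcal H^1)$ is then real analytic, and Lipschitz on bounded sets.

This proves the conjecture of [7] for the cubic equation and extends it to manifolds with boundary. To my knowledge, even the uniqueness statement is new for general bounded domains. Part (c) replaces the triple exponential $\mathcal H^2$ bound of [13] by a single exponential. Powers between three and five are not treated.

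For $k=0,1$ and $0<T\le1$, let $Y^k_T$ be the Banach space with norm
$$\|u\|_{Y_T^k}=\|u\|_{L^\infty(0,T;\mathcal H^k)}+T^{1/2}\|(i\partial_t+\Delta)u\|_{L^\infty(0,T;\mathcal H^{k-1})}.$$
Since $\mathcal H^1\subset L^6$, every solution on $[0,T]$ lies in $Y^1_T$.

**Theorem 2.** With norms on the left taken in $L^2([0,T]\times M)$,
$$\|uv\|_{L^2}\le CT^{1/4}\|u\|_{Y^0_T}\|v\|_{Y^1_T},\qquad \|v\nabla u\|_{L^2}\le CT^{1/4}\|u\|_{Y^1_T}\|v\|_{Y^1_T}.$$

### The idea

Let $u_N,v_L$ be free waves at frequencies $N\ge L$. Hani [10] (closed manifolds) and Planchon [13] (domains) proved the sharp bilinear estimate on time intervals of length $1/N$. Adding these up gives
$$\|u_Nv_L\|_{L^2([0,1]\times M)}\lesssim L\|u_N(0)\|_2\|v_L(0)\|_2 .$$
This just fails to be summable in $L$ for $v\in H^1$.

Blair, Huang and Sogge [2] improved on the analogous summation of linear Strichartz estimates in nonpositive curvature. They work on a longer time window, decompose into Schrödinger tubes localized in both direction and speed, and split the estimate according to height.

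We apply this scheme to the low-frequency factor. Curvature is not needed, because $v_L$ is slow: its tubes stay almost straight over many intervals of length $1/N$. The height of a tube will measure how much mass of $u_N$ it meets. Tubes of small height contribute little. Few tubes of large height pass through any one point, by a bush argument in the spirit of Bourgain [4]. This gains a power of $\min(N/L,L^{1/2})$.

The short-time estimates use the commutator methods of [9, 14], and we prove them in the form needed. Beyond textbook facts, we quote only the Calderón–Coifman–Meyer theorem ([8]; see [16, §3.6]). It says that if $|\partial^\gamma m(\xi)|\le C_\gamma\langle\xi\rangle^{1-|\gamma|}$ for all $\gamma$, then
$$\|[b,m(D)]\|_{L^2\to L^2}\le C\|b\|_{W^{1,\infty}}, \tag{1}$$
where $C$ depends on finitely many $C_\gamma$.

## 2. The Euclidean statement

Sections 2–5 take place on $\mathbb R^3$. We write $\|\cdot\|$ for the spatial $L^2$ norm and sum over repeated coordinate indices. For an interval $I$, $3I$ is its concentric triple. Implicit constants are absolute.

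Let $a(x)$ be a real symmetric matrix with
$$|a(x)-\mathrm{Id}|\le\varepsilon_0,\qquad |a(x)-a(x')|\le|x-x'|,$$
where $\varepsilon_0$ is a small absolute constant. Put $A=\operatorname{div}(a\nabla)$ and $\mathcal L=i\partial_t+A$. The operator $A$ maps $H^2$ to $L^2$, and by duality $L^2$ to $H^{-2}$.

**Theorem 3.** Let $u\in L^\infty(\mathbb R;L^2)$ and $v\in L^\infty(\mathbb R;H^1)$ satisfy
$$\|u\|_{L^\infty L^2}+\|\mathcal Lu\|_{L^\infty H^{-1}}\le1,\qquad \|\nabla v\|_{L^\infty L^2}+\|\mathcal Lv\|_{L^\infty L^2}\le1.$$
Then $\|uv\|_{L^2([0,1]\times\mathbb R^3)}\lesssim1$.

Call $f$ *regular* if $f\in W^{1,\infty}(\mathbb R;L^2)$ and its spatial Fourier support lies in a fixed compact set. For regular $f$,
$$\partial_t|f|^2=-2\operatorname{div}J[f]+2\operatorname{Im}(\bar f\mathcal Lf),\qquad J[f]=\operatorname{Im}(\bar f\,a\nabla f). \tag{2}$$
For $e\in\{\pm e_1,\pm e_2,\pm e_3\}$, a regular function has *type* $(N,e)$ if its Fourier support lies in $\{|\xi|\le2N,\ e\cdot\xi\ge N/4\}$.

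Take Littlewood–Paley decompositions $u=\sum_{N\ge1}u_N$ and $v=\sum_{L\ge1}v_L$ over dyadic integers. For $N\ge2$, the $N$th multiplier is supported in $N/2\le|\xi|\le2N$. Using a smooth conic partition, write $u_N=\sum_eu_N^e$ for $N\ge2$, where $e\cdot\xi\ge|\xi|/2$ on the Fourier support of $u_N^e$. Set
$$\alpha_N(t)^2=\sum_e\big(\|u_N^e\|^2+N^{-2}\|\mathcal Lu_N^e\|^2\big),\qquad \beta_L(t)^2=L^2\|v_L\|^2+\|\mathcal Lv_L\|^2 .$$

**Lemma 4.** For almost every $t$, $\sum_{N\ge2}\alpha_N(t)^2+\sum_{L\ge2}\beta_L(t)^2\lesssim1$. Moreover, $u_N^e$ has type $(N,e)$ and $v_L$ is regular.

*Proof.* Let $p\in C_c^\infty(\mathbb R^3\setminus0)$. Apply (1) to finite sums $\sum_N\pm Np(\xi/N)$ and average over the signs. This gives
$$\sum_N\|[a^{jk},Np(D/N)]f\|^2\lesssim\|f\|^2.$$
For a smooth compactly supported multiplier $P$,
$$[A,P]v=(\partial_ja^{jk})P\partial_kv+[a^{jk},\partial_jP]\partial_kv, \tag{3}$$
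$$[A,P]u=(\partial_ja^{jk})\partial_kPu+[a^{jk},\partial_j\partial_kP]u+\partial_jP\big((\partial_ka^{jk})u\big).$$
So for $P_N=p(D/N)$ we have $\sum_N\|[A,P_N]v\|^2\lesssim\|\nabla v\|^2$ and $\sum_NN^{-2}\|[A,P_N]u\|^2\lesssim\|u\|^2$. The bound follows from $\mathcal LP=P\mathcal L+[A,P]$. Regularity follows from $i\partial_t=\mathcal L-A$. ∎

Put $\omega(s)=\langle s\rangle^{-2}=(\arctan)'(s)$ and $w(x)=\langle x\rangle^{-10}$. A *$\lambda$-weight* is a positive $C^1$ function $W$ with
$$|\nabla W|\le12\lambda W,\qquad W(x)\le 2^6\langle\lambda(x-x')\rangle^{12}W(x').$$
If $\mu,r^{-1}\le\lambda$, then $\omega(\mu e\cdot x-c)$, $w((x-y)/r)$ and their product are $\lambda$-weights.

**Lemma 5.** Let $W$ be a $\lambda$-weight.

(a) If $N\ge\lambda$ and $\hat f$ is supported in $|\xi|\le10N$, then $\int W|f||\nabla f|\lesssim N\int W|f|^2$.

(b) There is an absolute $C_1$ such that, if $N\ge C_1\lambda$ and $f$ has type $(N,e)$, then
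$$\int W\,e\cdot J[f]\ge\frac N{10}\int W|f|^2 .$$

*Proof.* (a) A reproducing kernel and Cauchy–Schwarz give $|\nabla f|^2\lesssim N^5\langle N\cdot\rangle^{-20}*|f|^2$. Hence $\int W|\nabla f|^2\lesssim N^2\int W|f|^2$, which suffices.

(b) Choose a real $\eta\in C_c^\infty$ with $\eta(\xi)^2=e\cdot\xi-\frac18$ on $\{|\xi|\le2,\ e\cdot\xi\ge\frac14\}$, and let $S=\eta(D/N)$. Then
$$\frac1N\int W\operatorname{Im}(\bar f\,e\cdot\nabla f)=\frac18\int W|f|^2+\int W|Sf|^2+\operatorname{Re}\langle Sf,[S,W]f\rangle .$$
We have
$$|W(x)-W(x')|\lesssim\lambda|x-x'|\langle\lambda(x-x')\rangle^{12}W(x)^{1/2}W(x')^{1/2}.$$
Schur's test therefore gives $\|W^{-1/2}[S,W]W^{-1/2}\|_{L^2\to L^2}\lesssim\lambda/N$. So the right side of the identity is at least $(\frac18-C\lambda^2/N^2)\int W|f|^2$. By (a), replacing $\nabla f$ by $a\nabla f$ changes the left side by $O(\varepsilon_0)\int W|f|^2$. ∎

## 3. Three short-time estimates

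**Lemma 6 (mass in a slab).** Let $\psi$ have type $(N,e)$, and let $\rho\ge C_1/N$, $|I|\ge1/N$ and $c\in\mathbb R$. Then
$$\int_I\!\int\omega\Big(\frac{e\cdot x-c}\rho\Big)|\psi|^2\lesssim\rho\int_{3I}\big(\|\psi\|^2+N^{-2}\|\mathcal L\psi\|^2\big).$$

*Proof.* Let $G(t)=\int\arctan((e\cdot x-c)/\rho)|\psi|^2$. By (2) and Lemma 5(b),
$$\frac N{5\rho}\int\omega\Big(\frac{e\cdot x-c}\rho\Big)|\psi|^2\le G'+\pi\|\psi\|\|\mathcal L\psi\|.$$
Multiply by a cutoff $0\le\zeta\le1$ that equals $1$ on $I$, is supported in $3I$, and has $|\zeta'|\lesssim N$. Integrate by parts in $t$ and use $|G|\lesssim\|\psi\|^2$. ∎

**Lemma 7 (localized bilinear estimate).** There is an absolute $C_2$ with the following property. Let $N\ge C_2L$, $0<\mu\le L$, $L^{-1}\le r\le1$ and $|I|=\tau\ge1/N$. Let $\psi$ have type $(N,e)$. Let $f$ be regular, with Fourier support in $B(\xi_0,10\mu)\cap B(0,10L)$ for some $\xi_0$. Put
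$$w_y(x)=w\Big(\frac{x-y}r\Big),\qquad m(t)=\int w_y\big(r^{-1}|\psi|^2+N^{-2}|\mathcal L\psi|^2\big).$$
Then
$$\int_I\!\int w_y|\psi|^2|f|^2\lesssim\mu^2\int_{3I}m(t)\big(\|f\|^2+(r\tau)^2\|\mathcal Lf\|^2\big)\,dt .$$

*Proof.* Define
$$G(t)=\iint\arctan(\mu e\cdot(x-x'))\,w_y(x)|\psi(x)|^2|f(x')|^2\,dx\,dx'.$$
Let $\mathcal D(t)$ be the same integral with $\omega$ in place of $\arctan$. The Fourier support of $f$ gives
$$|f(x)|^2\lesssim\mu^3\int w(\mu(x-x'))|f(x')|^2dx'\le\mu^3\int\omega(\mu e\cdot(x-x'))|f(x')|^2dx'.$$
So the quantity to be estimated is $\lesssim\mu^3\int_I\mathcal D$.

Differentiate $G$ using (2) and integrate by parts. There are five terms.

- The term in which $J[\psi]$ meets the gradient of the arctangent is at least $\mu N\mathcal D/5$, by Lemma 5(b) in $x$.
- The term containing $J[f]$ is $O(\mu L\mathcal D)$, by Lemma 5(a) in $x'$. The first term absorbs it if $C_2$ is large.
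- The term containing $\nabla w_y\cdot J[\psi]$ is $O(Nm\|f\|^2)$, by Lemma 5(a).
- The term containing $\mathcal L\psi$ is $O(Nm\|f\|^2)$.
- The term containing $\mathcal Lf$ is $O(rm\|f\|\|\mathcal Lf\|)$. Since $N\tau\ge1$, this is $O(Nm\|f\|\cdot r\tau\|\mathcal Lf\|)$.

Hence
$$\tfrac1{10}\mu N\mathcal D\le G'+CNm\big(\|f\|^2+(r\tau)^2\|\mathcal Lf\|^2\big).$$
Also $|G|\lesssim m\|f\|^2$. Integrating against the cutoff $\zeta$ of Lemma 6 finishes the proof. ∎

From now on we take $C_2$ to be a power of two with $C_2\ge\max(C_1,2^8)$.

**Lemma 8 (interaction Morawetz estimate).** Let $f$ be regular with Fourier support in $|\xi|\le2N$, where $N\ge1$. If $|I|=1/N$, then
$$\int_I\|f\|_{L^4}^4\lesssim NS^2,\qquad S=N\int_I\big(\|f\|^2+N^{-2}\|\mathcal Lf\|^2\big).$$

*Proof.* Write $F=\mathcal Lf$, $n=|f|^2$, $Z=a\nabla f$, $p=\operatorname{Im}(\bar f\nabla f)$ and $J=ap$. By (2), $\sup_I\|f\|^2\lesssim S$. Set
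$$X=\frac x{|x|}*n,\qquad \mathcal M(t)=\int X\cdot J,\qquad \mathcal E=N^2\|f\|^4+N\|f\|^3\|F\|.$$
For $k\le2$ we have
$$\|\nabla^kX\|_\infty\lesssim\|\nabla^kn\|_{L^1}\lesssim N^k\|f\|^2. \tag{4}$$
In particular $|\mathcal M|\lesssim N\|f\|^4$.

Since $\partial_tf=i(Af-F)$,
$$\partial_tp_k=\partial_k\operatorname{Re}\big(\bar f(Af-F)\big)-2\operatorname{Re}\big(\overline{(Af-F)}\,\partial_kf\big).$$
Use $\operatorname{Re}(\bar fAf)=\frac12An-a\nabla f\cdot\nabla\bar f$ and $Af=\operatorname{div}Z$. In the sense of distributions, this gives
$$\partial_tp_k=\tfrac12\partial_kAn-2\partial_l\operatorname{Re}(\bar Z^l\partial_kf)-(\partial_ka)\nabla f\cdot\nabla\bar f-\partial_k\operatorname{Re}(\bar fF)+2\operatorname{Re}(\bar F\partial_kf).$$
Each term is an $L^1$ function or a first derivative of one. So, after mollification and truncation, the identity may be tested against the bounded Lipschitz field $aX$.

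Let $\Theta=\nabla^2|x|$, which is even and positive semidefinite. By (2),
$$\partial_tX=-2\Theta*J+2\frac x{|x|}*\operatorname{Im}(\bar fF).$$
Combining these formulas with (4),
$$\mathcal M'=2\iint\Theta_{jl}(x-x')\big[\operatorname{Re}(Z^j\bar Z^l)(x)\,n(x')-J^j(x)J^l(x')\big]-\frac12\int a^{jk}\partial_kX_j\,An+O(\mathcal E).$$

The double integral is nonnegative. Indeed, let $|\cdot|_\Theta$ be the seminorm defined by $\Theta(x-x')$. Then
$$|\Theta_{jl}J^j(x)J^l(x')|\le\tfrac12\big(|Z(x)|_\Theta^2\,n(x')+|Z(x')|_\Theta^2\,n(x)\big),$$
and we symmetrize in $x,x'$.

In the second term, integrate by parts twice. Any term in which a derivative falls on $a$ is $O(\mathcal E)$ by (4), and is not integrated further. What remains is
$$-\frac12\int a^{jk}a^{lm}(\partial_k\partial_l\partial_mX_j)\,n .$$
The map $n\mapsto\partial_k\partial_l\partial_mX_j$ is the Fourier multiplier $-8\pi\xi_j\xi_k\xi_l\xi_m/|\xi|^4$. So this expression equals $(4\pi+O(\varepsilon_0))\|n\|^2$.

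Thus $\|f\|_{L^4}^4\le\mathcal M'+C\mathcal E$. Integrate over $I$, noting that $\sup_I|\mathcal M|+\int_I\mathcal E\lesssim NS^2$. ∎

## 4. The gain beyond the semiclassical time

**Proposition 9.** If $C_2\le\kappa\le L^{1/2}$, then
$$\sum_{N\ge\kappa L}\int_0^1\|u_Nv_L\|^2\,dt\lesssim\kappa^{-1/12}\int_{-1}^2\beta_L^2\,dt .$$

*Proof.* Put
$$r=\kappa^{-1},\qquad\tau=r/L,\qquad K=\lfloor\kappa^{1/4}\rfloor\ge4 .$$
Then $K^4r\le1$, $r^{-1}\le L/K$, and $N\tau\ge1$ for all $N\ge\kappa L$. Write
$$h=v_L,\qquad\beta=\beta_L,\qquad\varrho=\sum_{N\ge\kappa L}\sum_e|u_N^e|^2.$$
Let $\mathcal I=[0,K\tau]$, $\mathcal I^*=[-\tau,(K+1)\tau]$ and $b=\int_{\mathcal I^*}\beta^2$. It suffices to prove
$$\int_{\mathcal I}\!\int\varrho|h|^2\lesssim K^{-1/3}b, \tag{5}$$
since we can then sum over consecutive translates of $\mathcal I$ covering $[0,1]$.

**Step 1: the high frequencies define a one-dimensional measure.** A *cell* is a pair $q=(j,y)$ with $0\le j<K$ and $y\in r\mathbb Z^3$. We identify it with $I_j\times(y+[-r/2,r/2]^3)$, where $I_j=[j\tau,(j+1)\tau]$. Set
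$$m_y(t)=\sum_{N\ge\kappa L}\sum_e\int w_y\big(r^{-1}|u_N^e|^2+N^{-2}|\mathcal Lu_N^e|^2\big),\qquad m(q)=\frac1\tau\int_{3I_j}m_y .$$
By Lemma 4,
$$m_y(t)\lesssim r^{-1}\quad\text{for almost every }t. \tag{6}$$
We claim that, for every $j$ and every ball $B$ of radius $\ell r$ with $\ell\ge1$,
$$\sum_{y\in B}m(j,y)\lesssim\ell. \tag{7}$$
Indeed, if $x_B$ is the centre of $B$, then $\sum_{y\in B}w_y(x)\lesssim\omega(e\cdot(x-x_B)/(\ell r))$ for each $e$. Apply Lemma 6 to $u_N^e$ on $3I_j$ with $\rho=\ell r$. For the terms containing $\mathcal Lu_N^e$, use $\sum_yw_y\lesssim1$. The left side of (7) is then $\lesssim\ell\tau^{-1}\int_{9I_j}\sum_N\alpha_N^2\lesssim\ell$.

**Step 2: tubes for the low frequency.** Take $\varphi\in C_c^\infty((-1,1)^3)$ whose integer translates sum to $1$. Decompose
$$h=\sum_{\xi\in\Xi}h_\xi,\qquad h_\xi=\varphi\big(K(D-\xi)/L\big)h,\qquad\Xi=\tfrac LK\mathbb Z^3\cap B(0,4L).$$
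Then $\#\Xi\lesssim K^3$ and $\sum_\xi\|h_\xi\|^2\lesssim L^{-2}\beta^2$. The convolution kernel $k$ of $\nabla\varphi(K(D-\xi)/L)$, the multiplier followed by a spatial gradient, satisfies $\int|x||k|\lesssim K$. So (3) gives
$$\|\mathcal Lh_\xi\|\lesssim K\beta. \tag{8}$$

A *tube* is a pair $\theta=(z,\xi)\in r\mathbb Z^3\times\Xi$, with axis
$$\gamma_\theta(t)=z+2t\,a(z)\xi .$$
For $t\in\mathcal I^*$, the map $z\mapsto2t\,a(z)\xi$ has Lipschitz constant at most $16Kr\le\frac12$. Hence $z\mapsto z+2t\,a(z)\xi$ is a bi-Lipschitz bijection of $\mathbb R^3$, and:

> $(*)$ For fixed $\xi$ and $t\in\mathcal I^*$, the points $\gamma_{(z,\xi)}(t)$ are $r/2$-separated, and every point of $\mathbb R^3$ is within $2r$ of one of them.

Define
$$W_\theta(t,x)=w\Big(\frac{x-\gamma_\theta(t)}r\Big),\qquad E_\theta(t)=\int W_\theta|h_\xi|^2,\qquad c_\theta=\sup_{\mathcal I^*}E_\theta .$$
We claim that
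$$\sum_\theta c_\theta\lesssim\frac b{L^2K\tau}. \tag{9}$$
By $(*)$, $\sum_\theta E_\theta\lesssim L^{-2}\beta^2$. By (2),
$$E_\theta'=2\int\nabla W_\theta\cdot\Big[(a(x)-a(z))\xi\,|h_\xi|^2+\operatorname{Im}\big(\bar h_\xi\,a(\nabla-i\xi)h_\xi\big)\Big]+2\int W_\theta\operatorname{Im}(\bar h_\xi\mathcal Lh_\xi).$$
Here $|a(x)-a(z)|\lesssim Kr\langle(x-\gamma_\theta(t))/r\rangle$ and $\|(\nabla-i\xi)h_\xi\|\lesssim(L/K)\|h_\xi\|$. Summing in $z$ with $(*)$,
$$\sum_z|E'_{(z,\xi)}|\lesssim\Big(KL+\frac L{Kr}\Big)\|h_\xi\|^2+\|h_\xi\|\|\mathcal Lh_\xi\|.$$
Now sum in $\xi$, using (8), Cauchy–Schwarz and $K^4r\le1$:
$$\sum_\theta|E_\theta'|\lesssim\Big(K+\frac1{Kr}+K^{5/2}\Big)\frac{\beta^2}L\lesssim\frac{\beta^2}{L^2K\tau}.$$
Since $c_\theta\le|\mathcal I^*|^{-1}\int_{\mathcal I^*}E_\theta+\int_{\mathcal I^*}|E_\theta'|$, this proves (9).

**Step 3: few heavy tubes meet any cell.** Say that $\theta$ *meets* $q=(j,y)$, written $\theta\sim q$, if $|\gamma_\theta(j\tau)-y|\le2r$. The *height* of $\theta$ is
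$$H(\theta)=\sum_{q\sim\theta}m(q).$$
By (7), each value of $j$ contributes at most an absolute constant $C_3$. So $H(\theta)\le C_3K$. Put $\Lambda=K^{2/3}$. Call $\theta$ *heavy* if $H(\theta)>(3C_3+1)\Lambda$, and *light* otherwise. We claim that, for every cell $q$,
$$\#\{\theta\text{ heavy}:\theta\sim q\}\lesssim K^{5/3}. \tag{10}$$

Suppose $\theta=(z,\xi)$ meets both $q=(j,y)$ and $q'=(j',y')$, and let $\ell=|j'-j|\ge1$. Then
$$|y'-y-2(j'-j)\tau\,a(z)\xi|\le4r .$$
In particular $|y'-y|\lesssim\ell r$. Since $|z-y|\lesssim Kr$, replacing $a(z)$ by $a(y)$ produces an error $O(K^2r^2)=O(r)$. So $q$ and $q'$ confine $\xi$ to a ball of radius $O(L/\ell)$. This leaves $O((K/\ell)^3)$ choices of $\xi$. By $(*)$, each allows $O(1)$ choices of $z$.

If $\theta\sim q$ is heavy, the cells $q'\sim\theta$ with $|j'-j|>\Lambda$ contribute at least $\Lambda$ to $H(\theta)$. Double counting and (7) give
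$$\Lambda\cdot\#\{\theta\text{ heavy}:\theta\sim q\}\lesssim\sum_{\Lambda<\ell\le K}\Big(\frac K\ell\Big)^3\ell\lesssim\frac{K^3}\Lambda,$$
which is (10).

**Step 4: the estimate on a cell.** Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-\frac12,\frac12]^3$ and $\hat\chi$ supported in the unit ball. Put $\chi_y(x)=\chi((x-y)/r)$. The Fourier support of $\chi_yh_\xi$ lies in $B(\xi,3L/K)$, and these balls have bounded overlap.

For each $q=(j,y)$ and $\xi\in\Xi$, use $(*)$ to choose a tube $\theta(q,\xi)\sim q$ with frequency $\xi$. For $t\in3I_j$, its axis is within $O(r)$ of $y$. Therefore
$$\|\chi_yh_\xi(t)\|^2\lesssim c_{\theta(q,\xi)},\qquad t\in3I_j. \tag{11}$$

Let $\Xi_q$ be the set of $\xi$ for which $\theta(q,\xi)$ is heavy, and let $f_q=\sum_{\xi\notin\Xi_q}\chi_yh_\xi$. By (10), on the cell $q$,
$$|h|^2\lesssim|f_q|^2+K^{5/3}\sum_{\xi\in\Xi_q}|\chi_yh_\xi|^2 .$$
Bounded overlap and Cauchy–Schwarz, respectively, give
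$$\|f_q\|^2\lesssim\sum_{\xi\notin\Xi_q}\|\chi_yh_\xi\|^2,\qquad\|\mathcal Lf_q\|^2\lesssim K^3\sum_\xi\|\mathcal L(\chi_yh_\xi)\|^2 .$$
Apply Lemma 7 with $\psi=u_N^e$ to $f_q$, taking $\mu=L$. Apply it also to each $\chi_yh_\xi$ with $\xi\in\Xi_q$, taking $\mu=L/K$. Sum over $N\ge\kappa L$ and $e$, and use (11):
$$\iint_q\varrho|h|^2\lesssim L^2\tau\,m(q)\Big(\sum_{\theta\sim q,\ \theta\text{ light}}c_\theta+K^{-1/3}\sum_{\theta\sim q}c_\theta\Big)+\mathcal R(q), \tag{12}$$
where
$$\mathcal R(q)=L^2K^3(r\tau)^2\int_{3I_j}m_y\sum_\xi\|\mathcal L(\chi_yh_\xi)\|^2\,dt .$$

**Step 5: summation over cells.** By the definition of height and by (9), the main terms in (12) sum to
$$L^2\tau\Big(\sum_{\theta\text{ light}}H(\theta)c_\theta+K^{-1/3}\sum_\theta H(\theta)c_\theta\Big)\lesssim L^2\tau K^{2/3}\sum_\theta c_\theta\lesssim K^{-1/3}b .$$
For the remainders, write
$$\mathcal L(\chi_yh_\xi)=\chi_y\mathcal Lh_\xi+2a\nabla\chi_y\cdot\nabla h_\xi+(A\chi_y)h_\xi .$$
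With (8), this gives
$$\sum_{y,\xi}\|\mathcal L(\chi_yh_\xi)\|^2\lesssim\big(K^5+r^{-2}+r^{-4}L^{-2}\big)\beta^2\lesssim r^{-2}\beta^2 .$$
By (6) and $L\tau=r$,
$$\sum_q\mathcal R(q)\lesssim L^2K^3(r\tau)^2r^{-3}b=K^3rb\le K^{-1}b .$$
This proves (5). ∎

## 5. Proof of Theorem 3

Write $\|\cdot\|_{t,x}$ for the norm of $L^2([0,1]\times\mathbb R^3)$. By Fatou's lemma, it is enough to bound the finite rectangular partial sums of $\sum_{N,L}u_Nv_L$ uniformly.

The frequencies $L\le C_2^2$ are harmless, because $\|v_L\|_\infty\lesssim\|v\|_{L^6}\lesssim1$ for each of them. Below, $L>C_2^2$.

**The terms $N\ge C_2L$.** For fixed $N$, the function $u_N\sum_{L\le N/C_2}v_L$ has Fourier support in $|\xi|\sim N$. So these terms contribute at most a constant times
$$\Big(\sum_N\Big(\sum_{L\le N/C_2}\|u_Nv_L\|_{t,x}\Big)^2\Big)^{1/2}.$$
Separate $N\le L^{3/2}$ from $N>L^{3/2}$. By Minkowski's inequality, with $\kappa$ dyadic, the expression is at most
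$$\sum_{\kappa\ge C_2}\Big(\sum_{L\ge\kappa^2}\|u_{\kappa L}v_L\|_{t,x}^2\Big)^{1/2}+\sum_L\Big(\sum_{N>L^{3/2}}\|u_Nv_L\|_{t,x}^2\Big)^{1/2}.$$
Apply Proposition 9, with $\kappa=L^{1/2}$ in the second sum, and then Lemma 4. The result is $\lesssim\sum_\kappa\kappa^{-1/24}+\sum_LL^{-1/48}\lesssim1$.

**The terms $N<C_2L$.** Put $p_N(t)=N^{-1/2}\|u_N\|_{L^4}$ and $s_L(t)=L^{1/2}\|v_L\|_{L^4}$. By Hölder's inequality and Schur's test,
$$\sum_{N<C_2L}\|u_Nv_L\|\le\sum_{N<C_2L}(N/L)^{1/2}p_Ns_L\lesssim\Big(\sum_Np_N^2\Big)^{1/2}\Big(\sum_Ls_L^2\Big)^{1/2}.$$
It remains to bound $\sum p_N^2$ and $\sum s_L^2$ in $L^2(0,1)$.

Bernstein's inequality gives $p_1\lesssim1$. Let $N\ge2$, let $I\subset[0,1]$ be a dyadic interval of length $1/N$, and write $(\cdot)_I$ for the average over $I$. Lemma 8 says that $(p_N^4)_I^{1/2}\lesssim(\alpha_N^2)_I$.

Let $\phi\ge0$ with $\|\phi\|_{L^2(0,1)}=1$, and let $\Phi$ be the dyadic maximal function of $\phi^2$. Then
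$$\int_I\phi\,p_N^2\lesssim(\phi^2)_I^{1/2}\int_I\alpha_N^2\le\int_I\Phi^{1/2}\alpha_N^2 .$$
Sum over $I$ and $N$. By Lemma 4 and the weak $(1,1)$ inequality,
$$\int_0^1\phi\sum_{N\ge2}p_N^2\lesssim\int_0^1\Phi^{1/2}\le\int_0^\infty\min(1,s^{-2})\,ds=2 .$$
Duality gives the bound for $\sum p_N^2$. The same argument applied to $Lv_L$, with $\beta_L$ in place of $\alpha_N$, gives the bound for $\sum s_L^2$. ∎

## 6. Proof of Theorem 2

Constants may now depend on $(M,g)$.

**Removing the boundary.** As in [3], double $M$ along its boundary using a geodesic collar. The doubled metric has the form $dx_3^2+g'(x',|x_3|)$ in the collar, so it is Lipschitz. Odd extension identifies $H^1_0(M)$ with the odd $H^1$ functions on the double. Even extension identifies $H^1(M)$ with the even ones.

Both extensions multiply the squared $L^2$ norm and the Dirichlet form by two. They therefore intertwine the Laplacians and the scales $\mathcal H^s$. So we may assume that $M$ has no boundary, that $g$ is Lipschitz, and that $M$ is compact or has finitely many Euclidean ends.

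**Extension in time.** An element of $Y^k_T$ is Lipschitz with values in $\mathcal H^{k-2}$. Its $\mathcal H^k$ bound therefore holds at every $t\in[0,T]$. Extend it to $\mathbb R$ by the free evolution. This does not increase either of the two $L^\infty$ norms in its definition.

**Localization.** Cover $M$ by finitely many charts, each a Euclidean end or a coordinate ball on which $|g^{-1}-\mathrm{Id}|\le\varepsilon_0$. On an end, let $a=\mathrm{Id}$. On a ball, let $a=g^{-1}$, extended to $\mathbb R^3$ by composing with the nearest-point projection onto the closed ball. Choose subordinate smooth cutoffs $\chi$, with bounded derivatives and $\sum\chi^2=1$.

In each chart, put $\vartheta=\sqrt{\det g}$. Then $\Delta=A+\mathbf b\cdot\nabla$ with $\mathbf b=a\nabla\log\vartheta\in L^\infty$. Hence, for almost every $t$,
$$\|\mathcal L(\chi v)\|\lesssim\|(i\partial_t+\Delta)v\|+\|v\|_{\mathcal H^1}. \tag{13}$$
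For $\varphi\in C_c^\infty(\mathbb R^3)$ we have $\chi\varphi\in\mathcal H^2$ and $\|\chi A\varphi-\Delta(\chi\varphi)\|\lesssim\|\varphi\|_{H^1}$. Testing the equation for $u$ against $\chi\varphi$ gives
$$\|\mathcal L(\chi\vartheta u)\|_{H^{-1}}\lesssim\|(i\partial_t+\Delta)u\|_{\mathcal H^{-1}}+\|u\|. \tag{14}$$
If $u\in Y_T^1$, then $\mathcal L\partial_l(\chi u)=\partial_l\mathcal L(\chi u)-\operatorname{div}((\partial_la)\nabla(\chi u))$. Therefore
$$\|\mathcal L\partial_l(\chi u)\|_{H^{-1}}\lesssim\|(i\partial_t+\Delta)u\|+\|u\|_{\mathcal H^1}. \tag{15}$$

**Scaling.** Let $\lambda=T^{1/2}$. If $T\le T_0(M,g)$, then $a(\lambda\cdot)$ has Lipschitz constant at most $1$ in every chart. Apply Theorem 3 to $f(\lambda^2t,\lambda x)$ and $h(\lambda^2t,\lambda x)$. Since $\|\lambda^2F(\lambda\cdot)\|_{H^{-1}}\le\lambda^{-1/2}\|F\|_{H^{-1}}$, we obtain
$$\|fh\|_{L^2([0,T]\times\mathbb R^3)}\lesssim\lambda^{1/2}\big(\|f\|_{L^\infty L^2}+\lambda\|\mathcal Lf\|_{L^\infty H^{-1}}\big)\big(\|\nabla h\|_{L^\infty L^2}+\lambda\|\mathcal Lh\|_{L^\infty L^2}\big).$$

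Take $h=\chi v$ and $f=\chi\vartheta u$, use (13) and (14), and sum over the charts. This gives the first estimate of Theorem 2. For the second, take $f=\partial_l(\chi u)$ and use (15). The extra term $\chi(\partial_l\chi)uv$ is controlled by the first estimate.

For $T_0<T\le1$, cover $[0,T]$ by boundedly many subintervals of length $T_0$. ∎

## 7. Proof of Theorem 1

Define
$$\mathcal N(u_1,u_2,u_3)(t)=\int_0^te^{i(t-s)\Delta}(u_1\bar u_2u_3)(s)\,ds .$$

**Lemma 10.** If $u_1,u_2,u_3\in Y^1_T$, then $\mathcal N(u_1,u_2,u_3)\in C([0,T];\mathcal H^1)$, and
$$\|\mathcal N(u_1,u_2,u_3)\|_{Y^1_T}\lesssim T^{1/2}\prod_i\|u_i\|_{Y^1_T}.$$

*Proof.* Let $G=u_1\bar u_2u_3$. Sobolev's inequality gives $\|G\|_{L^\infty L^2}\lesssim\prod_i\|u_i\|_{Y^1_T}$. This controls the second part of the $Y^1_T$ norm.

Let $\varphi\in\mathcal H^2$ and $z(s)=e^{is\Delta}\varphi$, so that $\|z\|_{Y^1_T}=\|\varphi\|_{\mathcal H^1}$. For an interval $I\subset[0,T]$,
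$$\Big\langle\int_Ie^{-is\Delta}G\,ds,\ (1-\Delta)\varphi\Big\rangle=\int_I\!\int_M\big(G\bar z+\nabla G\cdot\nabla\bar z\big). \tag{16}$$
To justify the integration by parts, note that $\mathcal H^2\subset W^{1,6}$, by $H^2$ elliptic regularity for Lipschitz coefficients. Approximate each $u_i(s)$ in $\mathcal H^1$ by bounded functions. Their products lie in $\mathcal H^1$ and converge to $G(s)$ in $L^2$, with gradients converging in $L^{6/5}$.

Pointwise, $|\nabla G||\nabla z|\le\sum|u_j\nabla u_i|\,|u_k\nabla z|$, where the sum is over permutations $(i,j,k)$ of $(1,2,3)$. Theorem 2 applied to $u_k\nabla z$ bounds (16) by
$$C\|\varphi\|_{\mathcal H^1}\Big(|I|\prod_i\|u_i\|_{Y_T^1}+T^{1/4}\sum\|u_k\|_{Y^1_T}\|u_j\nabla u_i\|_{L^2(I\times M)}\Big).$$
By duality, $\int_Ie^{-is\Delta}G\,ds$ lies in $\mathcal H^1$, with norm at most $C$ times the bracket. A second use of Theorem 2 bounds the bracket by $CT^{1/2}\prod_i\|u_i\|_{Y_T^1}$. The bracket also tends to zero as $|I|\to0$, which gives continuity. ∎

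By the symmetry $u(t)\mapsto\bar u(-t)$, we need only consider $t\ge0$. Let $T=cR^{-4}$ with $c$ small.

**Proof of (a).** By Lemma 10, the map
$$u\mapsto e^{it\Delta}u_0-i\sigma\mathcal N(u,u,u)$$
is a contraction of the ball of radius $2R$ in $Y^1_T\cap C([0,T];\mathcal H^1)$. It is a continuous real polynomial in $(u_0,u)$, and its $u$-derivative has norm $O(T^{1/2}R^2)\le\frac12$ on this ball. By the analytic implicit function theorem, the fixed point depends real analytically on $u_0$.

**Proof of (b).** It suffices to prove the estimate with constant $2$ on $[0,T']\subset I$, for any $T'\le T$, and then to iterate. The equation gives
$$\|u\|_{Y^1_{T'}}\le R+CT^{1/2}R^3\le2R,$$
and likewise for $\tilde u$. Let $d=u-\tilde u$. Duhamel's formula and Lemma 10 give
$$\|d\|_{Y^1_{T'}}\le\|d(0)\|_{\mathcal H^1}+CT^{1/2}R^2\|d\|_{Y^1_{T'}} .$$
Absorbing the last term proves the case $k=1$.

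For $k=0$, let $F=(i\partial_t+\Delta)d$. Then $|F|\lesssim(|u|^2+|\tilde u|^2)|d|$, so
$$\|F\|_{\mathcal H^{-1}}\lesssim\|F\|_{L^{6/5}}\lesssim R^2\|d\|.$$
Thus $\|d\|_{Y^0_{T'}}\lesssim\|d\|_{L^\infty L^2}$. The mass identity and Theorem 2 now give
$$\|d\|_{L^\infty L^2}^2\le\|d(0)\|^2+C\int_0^{T'}\!\!\int_M(|u|^2+|\tilde u|^2)|d|^2\le\|d(0)\|^2+CT^{1/2}R^2\|d\|_{L^\infty L^2}^2 .$$
Again we absorb the last term.

**Proof of (c).** Duhamel's formula gives
$$\|u(\delta)-u(0)\|\le\delta\big(\|\Delta u(0)\|+CR^3\big).$$
Apply (b) with $k=0$ to $u$ and $u(\cdot+\delta)$. It follows that $u$ is locally Lipschitz with values in $L^2$, and that
$$\|\partial_tu(t)\|\le2e^{CR^4t}\big(\|\Delta u(0)\|+CR^3\big)\quad\text{for almost every }t.$$
Since $\Delta u=-i\partial_tu+\sigma|u|^2u$, the claimed bound holds almost everywhere. It then holds everywhere by weak lower semicontinuity.

**Proof of (d).** Pairing the equation with $u$ gives conservation of mass. Let
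$$E(u)=\tfrac12\|\nabla u\|^2+\tfrac\sigma4\|u\|_{L^4}^4 .$$
For data in $\mathcal H^2$, the proof of (c) gives $u\in L^\infty_{\rm loc}\mathcal H^2\cap W^{1,\infty}_{\rm loc}L^2$. So $E(u(t))$ is locally Lipschitz, with derivative
$$\operatorname{Re}\langle-\Delta u+\sigma|u|^2u,\partial_tu\rangle=\operatorname{Re}\langle i\partial_tu,\partial_tu\rangle=0 .$$
By density of $\mathcal H^2$ in $\mathcal H^1$, part (a) and uniqueness, $E$ is locally constant along every solution.

If $\sigma=1$, mass and energy bound $\|u(t)\|_{\mathcal H^1}$ in terms of $\|u(0)\|_{\mathcal H^1}$. We can therefore iterate (a) with a fixed time step. This gives global existence and analyticity, and (b) gives the Lipschitz bound. ∎
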